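\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=2.2cm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\Ts}{t_{\mathrm{sep}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\curl}{curl}
\renewcommand{\div}{\operatorname{div}}

\title{On the confinement and filamentation of leapfrogging vortex rings}
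\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study whether thin vortex rings in the axisymmetric Euler equations leave a tail of vorticity behind them. For cores of thickness $\eps$ and of arbitrary shape, we prove that the support of each ring keeps a diameter $O(1/|\ln\eps|)$ on an interval of the leapfrogging time scale which depends neither on $\eps$ nor on the relative position of the rings. Two rings that start close enough therefore perform any prescribed number of complete leapfrogs with disjoint supports. The interval becomes arbitrarily long as the cores approach radially decreasing profiles, and circular cores leapfrog at least $c\,\eps^{-1/5}$ times. We also show that the boundary of Kelvin's atmosphere is the exact threshold between confinement and immediate filamentation. The proofs combine an adiabatic invariant of each core with a barrier argument of De Giorgi type.
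\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the support of thin vortex rings in a three-dimensional ideal fluid. Throughout, $\eps$ is the thickness of the rings and
\[
L:=|\ln\eps|.
\]
At leading order, a ring of circulation $\gamma$ and radius $r$ moves along its axis with Kelvin's speed $\gamma L/(4\pi r)$. Helmholtz \cite{Helm} predicted that two similar coaxial rings pass through each other again and again. This \emph{leapfrogging} takes place at mutual distances of order $L^{-1/2}$. Its period is of order $1/L$, a time in which the rings cover a distance of order one.

Write $x=(x_z,x_r)\in\R^2_+=\R\times(0,\infty)$ and $x^\perp=(-x_r,x_z)$. For axisymmetric flows without swirl, the potential vorticity $\omega$ solves
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u(t,x)=\frac1{2\pi}\int\cK(x,y)\,y_r\omega(t,y)\dd y,
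\end{equation}
where
\begin{equation}\label{green}
\cK(x,y)=\frac1{x_r}\nabla_x^\perp G(x,y),\qquad G(x,y)=-\int_0^\pi\frac{x_ry_r\cos\vartheta\dd\vartheta}{\sqrt{|x-y|^2+2x_ry_r(1-\cos\vartheta)}} .
\end{equation}
We keep the physical time $t$, so that the leapfrogging time is $Lt$.

Donati, Hientzsch, Lacave and Miot \cite{DHLM} derived the leapfrogging motion for cores of arbitrary shape, during a fraction of a period. The obstacle they meet is \emph{filamentation}. A particle that leaves the core no longer shares its speed, so the smallest leak could be drawn into a tail which reaches a length of order one within a period and lies on the path of the other ring. Accordingly, their axial bound on the support is only of order one. They ask whether such a tail really forms, and suggest that for general data the support should not be expected to stay localized in both directions during a full period \cite[Remark 1.3]{DHLM}.

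\begin{question}
Does the support of each ring remain much smaller than the distance between the rings on the time scale $1/L$? If so, for how many periods, and which data do produce a tail?
\end{question}

We answer the first question positively, give a lower bound on the number of periods in terms of the initial cores, and locate the threshold at which a tail forms at once.

\subsection{Main results}

Fix $N\ge1$, circulations $\gamma_1,\dots,\gamma_N\neq0$ of arbitrary signs, and $M\ge2$. Set $\ell:=L^{-3/5}$, which is much smaller than the leapfrogging distance. We consider points $X_i$, possibly depending on $\eps$, such that
\begin{equation}\label{H1}
2/M\le X_{i,r}\le M/2,\qquad |X_i-X_j|\ge2\ell\quad(i\ne j),
\end{equation}
and data $\omega_0=\sum_i\omega_{i,0}$ such that
\begin{equation}\label{H2}
\gamma_i\omega_{i,0}\ge0,\qquad\int x_r\omega_{i,0}\dd x=\gamma_i,\qquad|\omega_{i,0}|\le M\eps^{-2},\qquad\supp\omega_{i,0}\subset B(X_i,M/L).
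\end{equation}
All balls are closed. The main case is that of sharply concentrated data,
\begin{equation}\label{H3}
\supp\omega_{i,0}\subset B(X_i,\eps),
\end{equation}
which contains the class studied in \cite{DHLM}.

Let $\omega_i(t)$ be the transport of $\omega_{i,0}$ by the flow. We define the center and the radius of the $i$-th ring by
\begin{equation}\label{center}
b_i(t):=\frac{\int x\,x_r^{3/2}\omega_i(t,x)\dd x}{\int x_r^{3/2}\omega_i(t,x)\dd x},\qquad R_i(t):=b_{i,r}(t).
\end{equation}
The weight is explained by Lemma~\ref{lem:motion}. We call $\Ts\in(0,\infty]$ the largest time up to which $1/M\le R_i\le M$ and $|b_i-b_j|\ge\ell$ for all $i$ and all $j\neq i$.

The shape of the cores enters through one number. Let $g_i:=\gamma_i^{-1}x_r\omega_{i,0}\mathbf 1_{B(X_i,\eps)}$, and let $g_i^*$ be its symmetric decreasing rearrangement in $\R^2$. The \emph{energy defect} of the datum is
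\begin{equation}\label{defect}
D:=\max_i\Big\{\cI(g_i)-\cI(g_i^*)+L\Big(1-\int g_i\Big)\Big\},\qquad\cI(g):=\iint\ln\frac{|x-y|}\eps\,g(x)g(y)\dd x\dd y .
\end{equation}
It is nonnegative by Riesz's inequality. Under \eqref{H3} the last term vanishes and
\[
D\le C\max_i\|g_i-g_i^*(\cdot-X_i)\|_{L^1}\le 2C,
\]
with $C$ depending only on $M$ and $(\gamma_i)$, see \eqref{Ilip}. Thus $D$ is bounded for arbitrary cores, and small for cores that are close in $L^1$ to radially decreasing ones. If each $|\omega_{i,0}|$ is radially nonincreasing about $X_i$, for instance a circular patch, then $D=O(\eps)$.

\begin{theorem}\label{thm:main}
There exist $c,C,\eps_0>0$, depending only on $N$, $(\gamma_i)$ and $M$, with the following property. Let $\eps\le\eps_0$, assume \eqref{H1}--\eqref{H3}, and set
\[
\delta:=D+\eps^{3/5},\qquad T_\delta:=\min\big\{c\,\delta^{-1},\ L^{1/10}\delta^{-1/3}\big\}.
\]
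Then, for every $T\in[1/L,T_\delta]$, every $0\le t\le\min\{T/L,\Ts\}$ and every $i$, we have:
\begin{enumerate}[(i)]
\item Strong localization in both directions:
\[
\supp\omega_i(t)\subset B\Big(b_i(t),\,C\frac{\sqrt{\delta T}}{L}\Big).
\]
\item The law of motion, including the terms of order one:
\[
\bigg|\dot b_i-\frac{\gamma_i}{4\pi R_i}\Big(\ln\frac{8R_i}{a_i(t)}-\frac12\Big)e_z-\sum_{j\ne i}\frac{\gamma_j}{2\pi}\cK(b_i,b_j)\bigg|\le\frac CL,\qquad a_i(t):=\eps\, e^{\cI(g_i)}\sqrt{\frac{R_i(0)}{R_i(t)}} .
\]
\end{enumerate}
\end{theorem}

For arbitrary cores, $T_\delta$ is bounded below by a constant that depends neither on $\eps$ nor on the points $X_i$. It exceeds any given number when $D$ and $\eps$ are small, and $T_\delta\ge\eps^{-1/5}$ when $D\le\eps^{3/5}$. No regularity of the cores is needed. Part (ii) is Dyson's model \cite{Dyson}, with an effective core radius $a_i$ for general profiles. For a uniform disc of radius $a$ one has $a_i(0)\simeq ae^{-1/4}$, which gives Kelvin's constant $-1/4$.

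We next drop \eqref{H3} and allow a weak halo around the core. In the frame of a ring of radius $R$, and in units of $2R/L$, the streamlines outside the core are approximately the level sets of $\varphi$, where
\[
\varphi(y):=|y|\,e^{1+y_r},\qquad\cA_\lambda:=\{y\in\R^2:\ |y|\le1,\ \varphi(y)\le\lambda\}\quad(0<\lambda\le1).
\]
The closed streamlines fill $\cA_1$, whose boundary is a loop through the stagnation point $(0,-1)$. This is the \emph{atmosphere} of the ring in the sense of Kelvin; see \cite{CJS}.

\begin{theorem}\label{thm:threshold}
Fix $\delta\in(0,M]$. Assume \eqref{H1}, \eqref{H2} and $D\le\delta$.
\begin{enumerate}[(i)]
\item Let $0<\lambda<\lambda'<1$. There is $c>0$, independent of $\delta$, such that the following holds for small $\eps$. If $\supp\omega_{i,0}\subset X_i+\frac{2X_{i,r}}L\cA_\lambda$ for all $i$, then
\[
\supp\omega_i(t)\subset b_i(t)+\frac{2X_{i,r}}L\cA_{\lambda'}\qquad\text{for }0\le t\le\min\Big\{\frac c{\delta L},\Ts\Big\}.
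\]
\item Let $N=1$ and let $\mathcal C\subset\R^2$ be a compact set disjoint from $\cA_1$ and from the separatrix $\{\varphi=1\}$. There is $c>0$ such that the following holds for small $\eps$. If $\supp\omega_0$ meets $X_1+\frac{2X_{1,r}}L\mathcal C$, then
\[
\sup_{0\le t'\le t}\diam\supp\omega(t')\ge c\,Lt\qquad\text{for }L^{-3/2}\le t\le L^{-1}.
\]
\end{enumerate}
\end{theorem}

For example, let the support of a single ring be the disc of center $X_1$ and radius $2\varrho X_{1,r}/L$. The critical value of $\varrho$ is then the root $0.278\ldots$ of $\varrho e^{1+\varrho}=1$. Below it the vorticity is confined. Above it the support reaches a size of order one, however little vorticity lies outside the atmosphere.

\subsection{The limiting system}

In the leapfrogging regime,
\begin{equation}\label{regime}
\gamma_i=\gamma>0,\qquad X_i=X^*+L^{-1/2}Y_{i,0},
\end{equation}
where $X^*=(z^*,r^*)$ with $2/M<r^*<M/2$, and the $Y_{i,0}\in\R^2$ are fixed and distinct. The expected dynamics, in the time $s=Lt$, is
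\begin{equation}\label{LP}
\frac{\mathrm dY_i}{\mathrm ds}=\frac\gamma{2\pi}\sum_{j\ne i}\frac{(Y_i-Y_j)^\perp}{|Y_i-Y_j|^2}-\frac{\gamma}{4\pi(r^*)^2}Y_{i,r}\,e_z,\qquad Y_i(0)=Y_{i,0}.
\end{equation}
Its solutions are global and free of collisions \cite[Appendix C.1]{DHLM}. For $N=2$, the difference $Y_1-Y_2$ turns around the origin on a level curve of
\[
Q(W):=\ln|W|+\frac{W_r^2}{8(r^*)^2}.
\]
One turn is one complete leapfrog.

\begin{corollary}\label{cor:leap}
Assume \eqref{H2}, \eqref{H3} and \eqref{regime}, and let $T_\delta$ be as in Theorem~\ref{thm:main}. The following holds for small $\eps$, where the threshold on $\eps$ and the constants $C_T,C'$ may depend on $(Y_{i,0})$.
\begin{enumerate}[(i)]
\item Fix $T>0$. Then $L\Ts>\min\{T,T_\delta\}$, and for $0\le s\le\min\{T,T_\delta\}$,
\[
\supp\omega_i(s/L)\subset B\Big(X^*+\frac{\gamma s}{4\pi r^*}e_z+\frac{Y_i(s)}{\sqrt L},\ C_T\frac{\ln L}L\Big).
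\]
\item Let $N=2$, $W(s):=\sqrt L\,(b_1-b_2)(s/L)$ and $Q_0:=Q(Y_{1,0}-Y_{2,0})$. Then $L\Ts>T_\delta$, and on the whole interval $[0,T_\delta]$,
\[
|Q(W(s))-Q_0|\le C'\frac{\ln L}{\sqrt L},\qquad\frac{\mathrm d}{\mathrm ds}\arg W(s)\ge\frac\gamma{2\pi}e^{-2Q_0}.
\]
\end{enumerate}
\end{corollary}

Two rings thus complete at least $\lfloor\gamma e^{-2Q_0}T_\delta/(4\pi^2)\rfloor$ leapfrogs while their supports have diameter $O(1/L)$. Since $T_\delta$ does not depend on the positions, this number is as large as we wish for \emph{arbitrary} cores if $|Y_{1,0}-Y_{2,0}|$ is small. It is as large as we wish for \emph{arbitrary} positions if $D$ is small, and it is at least of order $\eps^{-1/5}$ for radially decreasing cores.

\subsection{Survey of previous results and outlook}

Benedetto, Caglioti and Marchioro \cite{BCM00} justified Kelvin's speed for one ring with a general core, in the sense that most of the circulation follows the ring. For several rings of distinct radii, Butt\`a and Marchioro \cite{BM} confined the supports in discs of fixed size for a short time. With Cavallaro \cite{BCM22} they reached all bounded values of $Lt$, with a support bound in the radial direction only. The same authors localized the support in both directions for rings of large radius \cite{BCM25}. In the present units, that result concerns times of order $L^{-2}$ \cite[Appendix B]{DHLM}. In the regime \eqref{regime}, \cite{DHLM} confines the supports, for small $Lt$, to boxes of radial size $L^{-1/2}$ and axial size one. We know of no earlier bound for general cores under which the diameter of the support tends to zero on the time scale $1/L$.

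Particular leapfrogging solutions were constructed by D\'avila, del Pino, Musso and Wei \cite{DDMW} for bounded $Lt$, and time-periodic ones by Garc\'ia, Hassainia and Hmidi \cite{GHH}. Jerrard and Smets \cite{JS} treated the Gross--Pitaevskii equation. Our results concern all data in the classes above.

In the opposite direction, Guo, Jeong and Zhao \cite{GJZ} followed the bulk of a single ring for all times. They proved that its support grows linearly if it has area at least $CL^{-2}$ with $C$ large, and so identified $1/L$ as the critical length. Theorem~\ref{thm:threshold} provides confinement below that length and the exact location of the transition. Its part (ii), unlike their result, is limited to $t\le1/L$.

The closest work in method is that of Meyer \cite{Meyer} on planar vortices whose energy defect is a power of $\eps$. He obtained confinement for algebraically long times. Two of our ingredients appear there: the control of the outlying vorticity by the defect, which refines an idea of Turkington \cite{Tur}, and the use of the co-moving stream function in place of the distance to the center. For rings, the self-induced speed diverges, the energy of each core varies by amounts of order $\sqrt L$, and we allow a defect of order one.

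\begin{remark}
We do not know whether data satisfying \eqref{H3} can produce a tail after the time $T_\delta/L$. In particular, strong localization for every bounded value of $Lt$ remains open for cores that are far from radially decreasing. The exponents $3/5$, $1/10$ and $1/5$ have not been optimized.
\end{remark}

\subsection{Strategy of the proof}

The energy $E$ of one ring is far from constant, but $E/R-\frac32\ln R$ is an adiabatic invariant. In volume-preserving coordinates this invariant is the planar logarithmic energy of the core. Hence the defect stays of order $\delta$, and a fraction at most $m\simeq\delta/L$ of the circulation can leave the core.

This fraction cannot simply fall behind, because it must first cross the closed streamlines of the atmosphere. To exploit this we need a frame whose velocity is known up to $O(\delta)$. The velocity of the usual center of vorticity contains a term of order one that depends on the instantaneous shape of the core. The weight in \eqref{center} removes that term, in the spirit of the impulse-weighted centroid of Helmholtz, Lamb and Saffman \cite{Saff}.

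What remains is the action of the outlying vorticity on itself. A barrier lemma shows that vorticity of one sign and of mass $m$ moves the edge of its own support by at most $C\sqrt{mt}$ in time $t$. For $t=T/L$ this is $C\sqrt{\delta T}/L$, which is smaller than the atmosphere as long as $\delta T$ is small. Applied backwards in time, the same lemma proves filamentation outside the atmosphere.

\subsection{Organization of the paper}

Section~\ref{sec:BS} contains the expansion of the Biot--Savart law, and Section~\ref{sec:ring} the bootstrap hypothesis. Section~\ref{sec:weak} deals with weak localization, and Section~\ref{sec:motion} with the motion of the center and the adiabatic invariant. Theorem~\ref{thm:main} and Corollary~\ref{cor:leap} are proved in Section~\ref{sec:strong}, and Theorem~\ref{thm:threshold} in Section~\ref{sec:threshold}.

\section{Well-posedness and Biot--Savart law}\label{sec:BS}

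If $\omega_0$ is bounded and compactly supported in $\R^2_+$, then \eqref{euler} has a unique global weak solution. The velocity is continuous and log-Lipschitz in space, its flow preserves $x_r\dd x$ and transports $\omega$, and the support remains compact in $\R^2_+$. See \cite{UY} and \cite[Proposition 2.1 and Corollary 2.2]{DHLM}. The total energy $-\iint G(x,y)\,x_r\omega(x)\,y_r\omega(y)\dd x\dd y$ and the impulse $\int x_r^3\omega\dd x$ are conserved. The probability measures
\[
\mu_i(t):=\gamma_i^{-1}x_r\omega_i(t,x)\dd x
\]
are transported by the flow. We use the notation
\[
K(\xi):=\frac{\xi^\perp}{|\xi|^2},\qquad k=k(x,y):=\ln\frac{8\sqrt{x_ry_r}}{|x-y|},\qquad\nu:=\frac{x-y}{|x-y|}.
\]

\begin{lemma}\label{lem:kernel}
Let $x_r,y_r\in[1/(2M),2M]$. Then, for $n\ge1$,
\begin{equation}\label{Gder}
|\nabla^n_{x,y}G(x,y)|\le C_n(1+|x-y|^{-n}).
\end{equation}
If moreover $|x-y|\le1/M$, then $k\ge1$ and
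\begin{gather}
G=-\sqrt{x_ry_r}\,(k-2)+G_2,\qquad|\nabla^nG_2|\le C|x-y|^{2-n}k\quad(0\le n\le2),\label{Gexp}\\
\cK(x,y)=K(x-y)+\frac1{2x_r}\big[(k-1)e_z-\nu_r\nu^\perp\big]+O(|x-y|\,k).\label{Kexp}
\end{gather}
\end{lemma}

\begin{proof}
We have $G=-\sqrt{x_ry_r}\,F(|x-y|^2/(x_ry_r))$, where $F$ is a combination of complete elliptic integrals. Their classical expansion reads $F(s)=F_1(s)\ln(8/\sqrt s)+F_2(s)$, with $F_1,F_2$ analytic near $0$, $F_1(0)=1$ and $F_2(0)=-2$; see \cite{GS}. This gives \eqref{Gder} and \eqref{Gexp} near the diagonal. Away from it, one differentiates under the integral in \eqref{green}. Since $e_r^\perp=-e_z$, \eqref{Gexp} yields
\[
\cK(x,y)=\sqrt{\frac{y_r}{x_r}}\Big[K(x-y)+\frac{k-1}{2x_r}e_z\Big]+O(|x-y|\,k).
\]
We conclude with $\sqrt{y_r/x_r}=1-(x_r-y_r)/(2x_r)+O(|x-y|^2)$.
\end{proof}

\section{One ring in the field of the others}\label{sec:ring}

From now on \eqref{H1} and \eqref{H2} hold and $\eps$ is small. Constants depend only on $N$, $(\gamma_i)$ and $M$, unless we indicate otherwise. Fix such a constant $\bar\delta\ge M$, so large that $D+1\le\bar\delta$ whenever \eqref{H3} holds. We work with parameters $\delta,d_1,\dots,d_N$ satisfying
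\begin{equation}\label{param}
\max\{D,\eps^{3/5}\}\le\delta\le\bar\delta,\qquad\sqrt\delta\,L^{-2}\le d_i\le\begin{cases}M/L&\text{if }N\ge2,\\1/(2M)&\text{if }N=1,\end{cases}
\end{equation}
and we set
\[
m:=\frac\delta L,\qquad\Lambda_i(t):=\iint k(x,y)\dd\mu_i(x)\dd\mu_i(y)-\frac32\ln R_i .
\]
The \emph{bootstrap hypothesis} on an interval $[0,t_1]$ is that $t_1\le\Ts$ and that, for all $i$ and all $t\le t_1$,
\begin{equation}\label{boot}
\supp\mu_i(t)\subset B(b_i(t),d_i),\qquad|\Lambda_i(t)-\Lambda_i(0)|\le\delta .
\end{equation}
It is assumed in all the estimates up to Proposition~\ref{prop:confine}. The centers are $C^1$ in time, while $\Lambda_i$ and the radius of the support about $b_i$ are continuous.

We focus on one ring and omit its index. Equation \eqref{euler} is invariant under $\omega\mapsto\alpha\omega(\alpha t,x)$, $\alpha>0$, and under $\omega\mapsto-\omega(t,-x_z,x_r)$. We may therefore assume that this ring has circulation $2\pi$, which only affects the constants. Then
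\[
u(x)=\int\cK(x,y)\dd\mu(y)+v(x),\qquad v=\frac1{x_r}\nabla^\perp\psi,\qquad\psi(x):=\sum_{j\ne i}\frac{\gamma_j}{2\pi}\int G(x,y)\dd\mu_j(y).
\]
For a test function $\phi$, exchanging $x$ and $y$ gives
\begin{equation}\label{weak}
\begin{gathered}
\ddt\int\phi\dd\mu=\int(\partial_t\phi+v\cdot\nabla\phi)\dd\mu+\iint\mathcal B_\phi\dd\mu\dd\mu,\\
\mathcal B_\phi(x,y):=\tfrac12\big[\nabla\phi(x)\cdot\cK(x,y)+\nabla\phi(y)\cdot\cK(y,x)\big].
\end{gathered}
\end{equation}

Let $B:=B(b,d)$ and $\sigma(t):=\int|x-b|\dd\mu$. We record two elementary bounds. First, the density of $\mu$ is at most $C\eps^{-2}$. Separating the region $|x-y|\le\eps^2$, we get for $x\in B$ and any measurable set $S$
\begin{equation}\label{logbound}
\int_Sk(x,y)\dd\mu(y)\le C\big(L\mu(S)+\eps\big).
\end{equation}
Second, \eqref{center} means that $\int\sqrt{x_r}\,(x-b)\dd\mu=0$. Therefore $\int(x-b)\dd\mu=\int(x-b)(1-\sqrt{x_r/R})\dd\mu=O(d\sigma)$, and Taylor's formula gives
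\begin{equation}\label{mean}
\Big|\int\phi\dd\mu-\phi(b)\Big|\le C\big(\|\nabla\phi\|_{L^\infty(B)}+\|\nabla^2\phi\|_{L^\infty(B)}\big)\,d\sigma .
\end{equation}

\begin{lemma}\label{lem:ext}
On $B$ we have $|\nabla^n\psi|\le C\ell^{-n}$ for $n=1,2,3$, and $|\nabla^n\partial_t\psi|\le CL\ell^{-1-n}$ for $n=1,2$.
\end{lemma}

\begin{proof}
The balls $B(b_j,d_j)$ are at mutual distance at least $\ell/2$, so the first bound follows from \eqref{Gder}. By \eqref{Kexp}, $|\mathcal B_\phi|\le C(\|\nabla^2\phi\|_\infty+k\|\nabla\phi\|_\infty)$, with norms taken on the ball of the ring. Hence, for $\phi$ independent of time, \eqref{weak}, \eqref{logbound} and $\ell^{-1}\le L$ give
\[
\Big|\ddt\int\phi\dd\mu_j\Big|\le C\big(\|\nabla^2\phi\|_\infty+L\|\nabla\phi\|_\infty\big).
\]
We apply this to $\phi=\nabla_x^nG(x,\cdot)$ for $x\in B$ and $j\ne i$.
\end{proof}

If $N\ge2$, then $\ell^{-3}d\le CL$. If $N=1$, all the terms involving $\psi$ vanish. We use this below without further mention.

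\section{Weak localization}\label{sec:weak}

All that we need to know about the interior of a core is the following bound.

\begin{proposition}\label{prop:weak}
On $[0,t_1]$ we have $\sigma\le Cmd$ and $\Lambda=L+O(1)$.
\end{proposition}

We recall that $\cI(g)\ge\cI(g^*)$ and $\|g^*-h^*\|_{L^1}\le\|g-h\|_{L^1}$ for bounded, compactly supported $g,h\ge0$ \cite[Theorems 3.7 and 3.5]{LL}. If $g$ and $h$ are bounded by $C\eps^{-2}$ and supported in a common ball of radius $C\eps$, their potentials for the kernel $\ln(|x-y|/\eps)$ are bounded on that ball. Thus
\begin{equation}\label{Ilip}
|\cI(g)|\le C,\qquad|\cI(g)-\cI(h)|\le C\|g-h\|_{L^1}.
\end{equation}
The next lemma is a variant of the far-field estimate in \cite[Theorem 1.2]{Meyer} which does not require a small defect. Set $\rho:=\eps^{19/20}$.

\begin{lemma}\label{lem:riesz}
Let $f\le C_0\eps^{-2}$ be a compactly supported probability density on $\R^2$, and let $0\le h\le f$ with $|\{h>0\}|\le C_0\eps^2$. Assume that, for some $\Delta\in[0,C_0]$,
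\[
\int(f-h)\le\Delta/L,\qquad\cI(f)\le\cI(h^*)+\Delta .
\]
If $\eps$ is small in terms of $C_0$, there is $p_*\in\R^2$ such that the mass $m'$ of $f$ outside $B(p_*,\rho)$ is at most $100\Delta/L$.
\end{lemma}

\begin{proof}
Constants in this proof depend on $C_0$. The bound on $f$ gives
\begin{equation}\label{neg}
\int\ln_-\frac{|p-p'|}\eps\,f(p')\dd p'\le C\qquad\text{for all }p,
\end{equation}
where $\ln_\pm$ are the positive and negative parts of the logarithm. By \eqref{Ilip}, $\cI(f)\le C$. So there is $p_*$ with $\int\ln_+(|p-p_*|/\eps)f(p)\dd p\le C$, and at least half of the mass of $f$ lies in $B(p_*,\rho/2)$.

Let $h':=h\mathbf 1_{B(p_*,\rho)}$. Then $\int(h-h')\le m'$ and $\int(f-h')\le m'+\Delta/L$. In the identity
\[
\cI(f)-\cI(h')=\iint\ln\frac{|p-p'|}\eps\,(f-h')(p)\,(f+h')(p')\dd p\dd p'
\]
we bound the negative part of the kernel by \eqref{neg}. In the positive part we keep only $p\notin B(p_*,\rho)$ and $p'\in B(p_*,\rho/2)$. This gives
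\[
\cI(f)-\cI(h')\ge\frac{m'}2\ln\frac\rho{2\eps}-C\Big(m'+\frac\Delta L\Big).
\]
On the other hand, $\cI(h')\ge\cI((h')^*)\ge\cI(h^*)-Cm'$ by \eqref{Ilip}. Hence $m'(L/40-C)\le2\Delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weak}]
By \eqref{param}, $md\ge\eps^{9/10}L^{-3}\ge\rho$. Since $b$ is the barycenter of a probability measure comparable to $\mu$, we have $\sigma\le C\iint|x-y|\dd\mu\dd\mu$. Consequently, if all but a mass $m'$ of $\mu$ lies in a set of diameter $\eta$, then
\begin{equation}\label{sig}
\sigma\le C(\eta+m'd).
\end{equation}
At $t=0$, the mass outside $B(X,\eps)$ is at most $D/L\le m$. Thus $\sigma(0)+|b(0)-X|\le Cmd$.

We pass to the coordinates
\[
\Theta_t(x):=\Big(\sqrt R\,(x_z-b_z),\ \frac{x_r^2-R^2}{2\sqrt R}\Big),\qquad\det\nabla\Theta_t=x_r .
\]
The image of $\mu(t)$ has the density $f_t=(2\pi)^{-1}\omega_i(t)\circ\Theta_t^{-1}$. Let $h_t\le f_t$ be the part carried by the particles coming from $B(X,\eps)$. The flow preserves $x_r\dd x$, so $h_t^*=h_0^*$. For $x,y\in B$,
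\[
\ln|\Theta_t(x)-\Theta_t(y)|=\ln(\sqrt R\,|x-y|)+O(|x-b|+|y-b|),
\]
and $k=\ln(8R/|x-y|)$ up to an error of the same size. It follows that
\begin{equation}\label{LamI}
\Lambda(t)=\ln\frac8\eps-\cI(f_t)+O(\sigma(t)).
\end{equation}

At $t=0$, compare $h_0$ with $\hat g(p):=R^{-1}g(p/\sqrt R)$, where $g=g_i$ is as in \eqref{defect} and $R=R(0)$. On $B(X,\eps)$ we have $x_r/R=1+O(md)$. Hence $\cI(h_0)=\cI(\hat g)+O(md)$. For the same reason, the distribution functions of $h_0$ and of $\hat g$ are both within $O(md)$, in $L^1(0,\infty)$, of
\[
s\mapsto R\,\big|\{x\in B(X,\eps):\ \omega_{i,0}(x)>2\pi s\}\big| ,
\]
so that $\|h_0^*-\hat g^*\|_{L^1}\le Cmd$. By scaling, $\cI(\hat g)-\cI(\hat g^*)=\cI(g)-\cI(g^*)\le D$. Finally, $\int(f_0-h_0)\le m$ gives $\cI(f_0)\le\cI(h_0)+CLm$. Altogether,
\[
\cI(f_0)\le\cI(h_0^*)+C\delta .
\]
With \eqref{Ilip} and \eqref{neg} this shows that $\cI(f_0)=O(1)$. So $\Lambda=L+O(1)$ by \eqref{LamI} and \eqref{boot}.

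Using \eqref{LamI} and \eqref{boot} again, we get $\cI(f_t)\le\cI(h_t^*)+C(\delta+\sigma(t))$. The map $\Theta_t$ is uniformly bi-Lipschitz on $B$, so Lemma~\ref{lem:riesz} and \eqref{sig} give
\[
\sigma(t)\le C\rho+C\frac{\delta+\sigma(t)}L\,d .
\]
We absorb $\sigma(t)$ in the left-hand side and use $\rho\le md$.
\end{proof}

Together with \eqref{logbound}, the proposition implies
\begin{equation}\label{err}
\iint(|x-b|+|y-b|)\,k(x,y)\dd\mu\dd\mu\le CL\sigma\le C\delta d .
\end{equation}

\section{Equation of the motion}\label{sec:motion}

\subsection{Motion of the center}

\begin{lemma}\label{lem:motion}
On $[0,t_1]$,
\[
\dot b=v(b)+\frac1{2R}\Big(\Lambda+\frac32\ln R-\frac12\Big)e_z+O(\delta d).
\]
\end{lemma}

\begin{proof}
Fix a time and a unit vector $e$, and let $\phi(x):=\sqrt{x_r/R}\;e\cdot(x-b)$, with $b$ and $R$ frozen at that time. Differentiating the identity $\int\sqrt{x_r}(x-b(t))\dd\mu=0$ by means of \eqref{weak}, we find
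\begin{equation}\label{bdot}
(e\cdot\dot b)\int\sqrt{x_r/R}\dd\mu=\int v\cdot\nabla\phi\dd\mu+\iint\mathcal B_\phi\dd\mu\dd\mu .
\end{equation}
We have $\nabla\phi(b)=e$ and $\nabla^2\phi(b)=(e\otimes e_r+e_r\otimes e)/(2R)$. By \eqref{Kexp}, up to an error $O((|x-b|+|y-b|)k)$, the kernel $\mathcal B_\phi$ equals
\[
\frac12\nu^\perp\cdot\nabla^2\phi(b)\nu+\frac e{2R}\cdot\big[(k-1)e_z-\nu_r\nu^\perp\big]
=\frac e{2R}\cdot\Big[(k-1)e_z+\frac12(\nu_z\nu-\nu_r\nu^\perp)\Big].
\]
Now $\nu_z\nu-\nu_r\nu^\perp=e_z$, so the direction $\nu$ disappears. This is the reason for the weight in \eqref{center}. By \eqref{err},
\[
\iint\mathcal B_\phi\dd\mu\dd\mu=\frac{e\cdot e_z}{2R}\Big(\Lambda+\frac32\ln R-\frac12\Big)+O(\delta d).
\]
By \eqref{mean} and Lemma~\ref{lem:ext}, $\int v\cdot\nabla\phi\dd\mu=e\cdot v(b)+O(L\sigma)$. The right-hand side of \eqref{bdot} is $O(L)$ and $\int\sqrt{x_r/R}\dd\mu=1+O(\sigma)$. Dividing by this factor costs another $O(L\sigma)=O(\delta d)$.
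\end{proof}

In particular, by \eqref{boot},
\begin{equation}\label{U}
\dot b=v(b)+U(R)\,e_z+O(\delta),\qquad U(R):=\frac1{2R}\Big(\Lambda(0)+\frac32\ln R-\frac12\Big)=\frac L{2R}+O(1).
\end{equation}

\subsection{An adiabatic invariant}

\begin{proposition}\label{prop:adiab}
On $[0,t_1]$ we have $|\Lambda(t)-\Lambda(0)|\le C(1+Lt)\,\delta d$.
\end{proposition}

\begin{proof}
Let $E:=-\iint G\dd\mu\dd\mu$. By \eqref{Gexp} and \eqref{err},
\begin{equation}\label{E}
E=R\Big(\Lambda+\frac32\ln R-2\Big)+O(\delta d).
\end{equation}
With $\Psi:=\int G(\cdot,y)\dd\mu(y)$ we have $u\cdot\nabla(\Psi+\psi)=0$. We differentiate $E$ along the flow, which is allowed because the density is bounded and $\nabla G$ is locally integrable. This gives
\[
\dot E=-2\int u\cdot\nabla\Psi\dd\mu=2\int u\cdot\nabla\psi\dd\mu=2\ddt\int\psi\dd\mu-2\int\partial_t\psi\dd\mu .
\]
Set $\widetilde E:=E-2\int(\psi-\psi(b))\dd\mu$. By \eqref{mean} and Lemma~\ref{lem:ext}, $\widetilde E$ also satisfies \eqref{E}, and
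\[
\ddt\widetilde E=2\nabla\psi(b)\cdot\dot b-2\int\big(\partial_t\psi-\partial_t\psi(b)\big)\dd\mu=2\nabla\psi(b)\cdot\dot b+O(L\delta d).
\]
Lemma~\ref{lem:motion} now reads
\[
\dot b=v(b)+\frac1{2R}\Big(\frac{\widetilde E}R+\frac32\Big)e_z+O(\delta d).
\]
We use $\nabla\psi\cdot v=0$, $\partial_z\psi(b)/R=v_r(b)=\dot R+O(\delta d)$ and $\widetilde E=O(L)$ to obtain
\[
\ddt\widetilde E=\Big(\frac{\widetilde E}R+\frac32\Big)\dot R+O(L\delta d),\qquad\text{that is,}\qquad\ddt\Big(\frac{\widetilde E}R-\frac32\ln R\Big)=O(L\delta d).
\]
The quantity under the last derivative is $\Lambda-2+O(\delta d)$, and we integrate in time.
\end{proof}

\section{Strong localization}\label{sec:strong}

\subsection{A barrier lemma}

The following lemma is independent of what precedes. It relies on the symmetrization of nested cut-offs introduced by Marchioro and Pulvirenti \cite{MP}; see \cite{ISG,CFW} for planar confinement bounds and \cite{BCM25,DHLM} for rings. We let the cut-offs move, which leaves a purely quadratic recursion, and close it as in De Giorgi's iteration \cite{DG}. The mass beyond the barrier is then exactly zero, and the size of the density plays no role.

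\begin{lemma}\label{lem:barrier}
There is an absolute constant $c_0>0$ with the following property. Let $(\mu_t)_{0\le t\le\tau}$ be nonnegative measures on $\R^2$ with bounded, compactly supported densities, transported by the flow of a continuous field $V$. Let $\phi(t,\cdot)$ be defined on a convex set containing $\supp\mu_t$, with $\phi_+=\max(\phi,0)$ continuous in $(t,x)$. On $\{\phi>0\}$, let $\phi$ be $C^1$ in $(t,x)$ and $C^2$ in $x$, with $|\nabla\phi|\le\eta^{-1}$ and $|\nabla^2\phi|\le\eta^{-2}$ for some $\eta>0$. Assume that:
\begin{enumerate}[(a)]
\item $\phi(0,\cdot)\le0$ on $\supp\mu_0$;
\item there are sets $S_t\supset\{\phi(t,\cdot)>0\}$ with $\mu_t(S_t)\le\bar m$, where $\bar m\tau\le c_0\eta^2$;
\item at the points $x\in\supp\mu_t$ where $\phi>0$, and for a fixed choice of the sign,
\[
(\partial_t+V\cdot\nabla)\phi\le\pm\nabla\phi\cdot\int_{S_t}K(x-y)\dd\mu_t(y)+\frac1{2\tau}.
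\]
\end{enumerate}
Then $\phi(t,\cdot)\le2$ on $\supp\mu_t$ for all $t\in[0,\tau]$.
\end{lemma}

\begin{proof}
Let $\widetilde\phi:=\phi-t/\tau$. Define the nested sets $S^0_t:=S_t$ and $S^n_t:=\{\widetilde\phi(t,\cdot)>1-2^{-n}\}$ for $n\ge1$, and put $m_n:=\sup_t\mu_t(S_t^n)$. We claim that
\begin{equation}\label{DGind}
m_n\le4^{1-n}\bar m .
\end{equation}
This is clear for $n=0,1$. Assume it up to some rank $n\ge1$.

Let $x\in S^n_t$ and $y\in S^j_t\setminus S_t^{j+1}$ be points of the support, with $0\le j\le n-2$. Then $\phi_+(x)-\phi_+(y)\ge2^{-j-2}$. As $\phi_+$ is $\eta^{-1}$-Lipschitz in space, $|x-y|\ge2^{-j-2}\eta$. Therefore, if $c_0\le1/64$,
\[
|\nabla\phi(x)|\int_{S^0_t\setminus S_t^{n-1}}\frac{\mathrm d\mu_t(y)}{|x-y|}\le\frac1{\eta^2}\sum_{j\ge0}2^{j+2}4^{1-j}\bar m=\frac{32\bar m}{\eta^2}\le\frac1{2\tau}.
\]
By (c), on $S_t^n\cap\supp\mu_t$,
\[
(\partial_t+V\cdot\nabla)\widetilde\phi\le\pm\nabla\widetilde\phi\cdot\int_{S_t^{n-1}}K(x-y)\dd\mu_t(y).
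\]

Choose a smooth nondecreasing function $\chi$, equal to $0$ below $1-2^{-n}$ and to $1$ above $1-2^{-n-1}$, with $|\chi'|^2+|\chi''|\le C4^n$. Then $\zeta:=\chi(\widetilde\phi)$ satisfies $|\nabla^2\zeta|\le C4^n\eta^{-2}$. Since $\chi'\ge0$ and $K$ is odd,
\begin{align*}
\ddt\int\zeta\dd\mu_t&\le\pm\iint_{S_t^{n-1}\times S_t^{n-1}}\nabla\zeta(x)\cdot K(x-y)\dd\mu_t\dd\mu_t\\
&=\pm\frac12\iint_{S_t^{n-1}\times S_t^{n-1}}\big(\nabla\zeta(x)-\nabla\zeta(y)\big)\cdot K(x-y)\dd\mu_t\dd\mu_t\le C\frac{4^n}{\eta^2}m_{n-1}^2 .
\end{align*}
By (a), $\int\zeta\dd\mu_0=0$. Hence
\[
m_{n+1}\le C\tau\eta^{-2}\,4^n\,4^{4-2n}\bar m^2\le4^4Cc_0\,4^{-n}\bar m ,
\]
which proves \eqref{DGind} at rank $n+1$ if $c_0$ is small. Letting $n\to\infty$, we get $\mu_t(\{\widetilde\phi>1\})=0$. The continuity of $\phi_+$ gives the conclusion.
\end{proof}

\subsection{The stream function in the moving frame}

We return to one ring and write $\xi:=x-b$.

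\begin{lemma}\label{lem:vel}
Let $0<\eta\le M/L$ and $S:=\{y:|y-b|\ge\eta/2\}$. Then $\mu(S)\le Cmd/\eta$, and for $\eta\le|\xi|\le d$,
\[
u(x)-\dot b=\cK(x,b)-U(R)e_z+v(x)-v(b)+\int_SK(x-y)\dd\mu(y)+O\Big(\frac{md}{\eta^2}+\delta\Big).
\]
\end{lemma}

\begin{proof}
The bound on $\mu(S)$ follows from Proposition~\ref{prop:weak}. We write
\[
\int\cK(x,y)\dd\mu(y)-\cK(x,b)=\int_{S^c}\big(\cK(x,y)-\cK(x,b)\big)\dd\mu(y)-\mu(S)\cK(x,b)+\int_S\cK(x,y)\dd\mu(y).
\]
By \eqref{Gder}, the first two terms are $O(\sigma/\eta^2+\mu(S)/\eta)$. By \eqref{Kexp} and \eqref{logbound}, replacing $\cK(x,y)$ with $K(x-y)$ in the third one costs $O(L\mu(S)+\eps)$. We conclude with $L\le M/\eta$, $\eps\le\delta$ and \eqref{U}.
\end{proof}

In the rest of this subsection, $d\le M/L$. Since $\div v=-v_r/x_r$, there is a quadratic form $q=q_t$ such that
\begin{equation}\label{q}
(\xi\cdot\nabla)v(b)=\nabla^\perp q(\xi)-\frac{v_r(b)}{2R}\,\xi .
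\end{equation}
By Lemma~\ref{lem:ext} and $|\dot b|\le CL$, its coefficients are $O(\ell^{-2})$ and their time derivatives are $O(L\ell^{-3})$. We define
\[
H(t,x):=\frac1R\Big[G(x,b)+\frac{U(R)}2(x_r^2-R^2)\Big]+q(\xi)+\ln(8R^{3/2})-2,
\]
with $H=-\infty$ at $x=b$. The additive term is chosen to compensate for the contraction in \eqref{q}.

\begin{lemma}\label{lem:H}
For $0<|\xi|\le d$,
\begin{equation}\label{Hshape}
H=\ln(\sqrt R\,|\xi|)+\frac L{2R}\xi_r+O(L^{-4/5}).
\end{equation}
Fix $\theta\in(0,1)$ and let $S:=\{y:|y-b|\ge\theta d/2\}$. For $\theta d\le|\xi|\le d$ we have $|\nabla^nH|\le C_\theta d^{-n}$, $n=1,2$, and
\begin{equation}\label{Htransport}
(\partial_t+u\cdot\nabla)H=\nabla H\cdot\int_SK(x-y)\dd\mu(y)+O_\theta\Big(\frac m{d^2}+\ell^{-3}d\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $G_1(\zeta):=G(e_r+\zeta,e_r)-\ln(|\zeta|/8)-2$. By \eqref{Gexp}, $|\nabla^nG_1(\zeta)|\le C|\zeta|^{1-n}\big|\ln|\zeta|\big|$ for small $\zeta$ and $n\le2$. The kernel $G$ is homogeneous of degree one and invariant under axial translations. Hence $H=\mathsf H(\xi,R)+q(\xi)$, where
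\[
\mathsf H(\xi,R):=\ln(\sqrt R\,|\xi|)+G_1(\xi/R)+U(R)\Big(\xi_r+\frac{\xi_r^2}{2R}\Big).
\]
Since $\ell^{-2}d^2\le CL^{-4/5}$, this gives \eqref{Hshape} and the bounds on $\nabla^nH$. In the annulus $\theta d\le|\xi|\le d$ we have $\big|\ln|\xi|\big|\le C_\theta L$, and so
\begin{equation}\label{Hder}
\xi\cdot\nabla H=1+O_\theta(Ld),\qquad\partial_R\mathsf H=\frac1{2R}+O_\theta(Ld).
\end{equation}

By definition, $\frac R{x_r}\nabla^\perp H=\cK(x,b)-U(R)e_z+\frac R{x_r}\nabla^\perp q$. We apply Lemma~\ref{lem:vel} with $\eta=\theta d$, expand $v$ by \eqref{q}, and note that $\delta=mL\le Mm/d$. We obtain
\[
u-\dot b=\frac R{x_r}\nabla^\perp H-\frac{v_r(b)}{2R}\xi+\int_SK(x-y)\dd\mu(y)+O_\theta\Big(\frac md+\ell^{-3}d^2\Big).
\]
Insert this in
\[
(\partial_t+u\cdot\nabla)H=(\partial_tq)(\xi)+\dot R\,\partial_R\mathsf H+\nabla H\cdot(u-\dot b).
\]
The term containing $\nabla^\perp H$ drops out, and $(\partial_tq)(\xi)=O(L\ell^{-3}d^2)=O(\ell^{-3}d)$. Finally, by \eqref{Hder} and \eqref{U},
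\[
\dot R\,\partial_R\mathsf H-\frac{v_r(b)}{2R}\,\xi\cdot\nabla H=O_\theta(\delta+L\ell^{-1}d).
\]
This proves \eqref{Htransport}, because $\delta\le Cm/d^2$ and $L\ell^{-1}\le\ell^{-3}$.
\end{proof}

\begin{proposition}\label{prop:confine}
For $\theta\in(0,1)$ and $\beta>0$ there is $c_{\theta,\beta}>0$ such that the following holds. Let $H_*\in\R$ be such that $H(0,\cdot)\le H_*$ on $\supp\mu(0)$, and $H(t,\cdot)\le H_*$ on $B(b(t),\theta d)$ for all $t\le t_1$. If
\begin{equation}\label{small}
t_1\Big(\frac m{d^2}+\ell^{-3}d\Big)\le c_{\theta,\beta},
\end{equation}
then $H(t,\cdot)\le H_*+\beta$ on $\supp\mu(t)$ for all $t\le t_1$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:barrier} on the balls $B(b(t),d)$, with $\tau=t_1$, $\phi=2(H-H_*)/\beta$, and the sets $S$ of Lemma~\ref{lem:H}. The set $\{\phi>0\}$ lies in the annulus of that lemma. We can take $\eta=d/C_{\theta,\beta}$ and, by Lemma~\ref{lem:vel}, $\bar m=C_\theta m$. Conditions (b) and (c) then follow from \eqref{small} and \eqref{Htransport}.
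\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:main}}

Let $C_1\ge1$ be a constant to be chosen, and take
\[
c:=C_1^{-2},\qquad d_i=d:=C_1\frac{\sqrt{\delta T}}L .
\]
Then $\sqrt\delta L^{-3/2}\le d\le1/L$, so \eqref{param} holds. Initially $\supp\mu_i\subset B(b_i,2\eps)$, and $\eps=o(d)$. Let $t_1>0$ be the largest time, not exceeding $\min\{T/L,\Ts\}$, up to which \eqref{boot} holds.

By \eqref{Hshape}, $\big|H-\ln|\xi|\big|\le C_2$ on $B(b,d)\setminus\{b\}$, with $C_2$ depending only on $M$. Set
\[
\theta:=e^{-2C_2-2},\qquad\beta:=1,\qquad H_*:=\ln d-C_2-2 .
\]
Then $H\le H_*$ on $B(b,\theta d)$, and at $t=0$ this ball contains the support. Since $\delta^{1/2}T^{3/2}\le L^{3/20}$ and $\ell^{-3}=L^{9/5}$,
\[
t_1\Big(\frac m{d^2}+\ell^{-3}d\Big)\le C_1^{-2}+C_1L^{-1/20}.
\]
Thus \eqref{small} holds for every ring if we choose first $C_1$ large and then $\eps_0$ small. Proposition~\ref{prop:confine} gives $H\le H_*+1$ on the support, that is, $\supp\mu_i(t)\subset B(b_i(t),d/e)$. Moreover,
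\[
(1+Lt_1)\,d\le L^{-1}+C_1L^{-17/20},
\]
so Proposition~\ref{prop:adiab} gives $|\Lambda_i(t)-\Lambda_i(0)|\le\delta/2$. Both conditions in \eqref{boot} are strictly improved. By continuity, $t_1=\min\{T/L,\Ts\}$, and (i) follows.

Since $\delta T\le1$ and $d\le1/L$, Proposition~\ref{prop:adiab} also yields
\begin{equation}\label{Lamsharp}
|\Lambda_i(t)-\Lambda_i(0)|\le C/L .
\end{equation}
By \eqref{H3}, $\Lambda_i(0)+\frac32\ln R_i=\ln(8R_i/a_i(t))+O(\eps)$. By \eqref{mean} applied to the $j$-th ring,
\[
\int\cK(b_i,y)\dd\mu_j(y)=\cK(b_i,b_j)+O(\ell^{-3}md^2),
\]
and this error is $O(1/L)$. Inserting these three facts in Lemma~\ref{lem:motion} and restoring the circulation $\gamma_i$, we obtain (ii).\qed

\subsection{Limiting trajectories}

\begin{proof}[Proof of Corollary~\ref{cor:leap}]
We apply Theorem~\ref{thm:main} with $T_\delta$ in place of $T$. Define $Y_i^\eps(s)$ by
\[
b_i(s/L)=X^*+\frac{\gamma s}{4\pi r^*}e_z+\frac{Y^\eps_i(s)}{\sqrt L}.
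\]
Given a large constant $A$, let $s_1\le T_\delta$ be the largest time up to which
\begin{equation}\label{Abound}
|Y^\eps_{i,r}|\le A,\qquad A^{-1}\le|Y^\eps_i-Y_j^\eps|\le A\quad(i\ne j).
\end{equation}
For small $\eps$ we have $s_1<L\Ts$, because $\ell=o(L^{-1/2})$. On $[0,s_1]$, we have $\cK(b_i,b_j)=K(b_i-b_j)+O_A(\ln L)$ and $\ln(8R_i/a_i)=L+O(1)$. By Theorem~\ref{thm:main}(ii), $(Y_i^\eps)$ therefore solves \eqref{LP} up to an error $O_A(\ln L/\sqrt L)$, with $Y_i^\eps(0)=Y_{i,0}+O(\eps\sqrt L)$.

For (i), choose $A$ so that the solution of \eqref{LP} satisfies \eqref{Abound} strictly on $[0,T]$. Gronwall's lemma gives $|Y_i^\eps-Y_i|\le C_T\ln L/\sqrt L$ up to $\min\{T,s_1\}$. Hence $s_1\ge\min\{T,T_\delta\}$, and (i) follows from Theorem~\ref{thm:main}(i).

For (ii), put $y_i:=Y^\eps_{i,r}=\sqrt L(R_i-r^*)$. Below, ``const'' denotes quantities that are independent of time. Conservation of the impulse and \eqref{mean} give $R_1^2+R_2^2=\mathrm{const}+O(L^{-3})$. As $2r^*LR_i=L(R_i^2+(r^*)^2)-y_i^2$, we get
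\begin{equation}\label{imp}
L(R_1+R_2)=\mathrm{const}-\frac{y_1^2+y_2^2}{2r^*}+O(L^{-2}).
\end{equation}
In particular $y_1+y_2=\mathrm{const}+O_A(L^{-1/2})$. The total energy, which is a multiple of $E_1+E_2-2\iint G\dd\mu_1\dd\mu_2$, is conserved as well. By \eqref{E}, \eqref{Lamsharp} and $\Lambda_i(0)=L+O(1)$,
\[
E_i=LR_i+\mathrm{const}+O_A(L^{-1/2}).
\]
By \eqref{Gexp} and the bound on the supports,
\[
\iint G\dd\mu_1\dd\mu_2=r^*\ln|W|+\mathrm{const}+O_A(\ln L/\sqrt L).
\]
We combine these relations with \eqref{imp} and $2(y_1^2+y_2^2)=(y_1+y_2)^2+W_r^2$. The result is
\[
Q(W(s))=Q_0+O_A(\ln L/\sqrt L)\qquad\text{on }[0,s_1],
\]
with an error that does not grow with $s$. The set $\{|Q-Q_0|\le1\}$ is compact in $\R^2\setminus\{0\}$. So \eqref{Abound} is strictly improved if $A$ was chosen large in terms of $(Y_{i,0})$, and $s_1=T_\delta$. Finally, the approximate equation \eqref{LP} gives
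\[
\frac{\mathrm d}{\mathrm ds}\arg W=\frac\gamma{\pi|W|^2}\Big(1+\frac{W_r^2}{4(r^*)^2}\Big)+O_A\Big(\frac{\ln L}{\sqrt L}\Big),
\]
and we conclude with $|W|\le e^{Q(W)}$.
\end{proof}

\section{The threshold for filamentation}\label{sec:threshold}

In this section $\delta$ is fixed, and $o(1)$ refers to $\eps\to0$. Initially the mass outside $B(X_i,\eps)$ is at most $m$ and lies in $B(X_i,M/L)$. Hence
\begin{equation}\label{b0}
|b_i(0)-X_i|\le CL^{-2}.
\end{equation}

\subsection{Confinement inside the atmosphere}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}(i)]
Take $d_i:=2X_{i,r}/L$. On the unit disc $\varphi(y)\ge|y|$, so $\cA_\lambda\subset B(0,\lambda)$. By \eqref{b0}, \eqref{boot} holds strictly at $t=0$. Let $t_1\le\min\{c/(\delta L),\Ts\}$ be the largest time up to which it holds.

By \eqref{U}, $|\dot R|\le C\ell^{-1}$, so $R=X_r+o(1)$ on $[0,t_1]$. In the variable $y=\xi/d$, \eqref{Hshape} becomes
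\[
H=H_0+\ln\varphi(y)+o(1),\qquad H_0:=\ln(\sqrt{X_r}\,d)-1 .
\]
Let $\theta:=\lambda e^{-2}$, $\beta:=\frac13\ln(\lambda'/\lambda)$ and $H_*:=H_0+\ln\lambda+\beta$. We have $\varphi\le\lambda$ for $|y|\le\theta$, and $\varphi\le\lambda+o(1)$ on the initial support. So $H\le H_*$ on both sets. The left-hand side of \eqref{small} is at most $Cc+o(1)$, with $C$ independent of $\delta$. For small $c$, Proposition~\ref{prop:confine} gives $\varphi(y)\le\lambda'$ on the support, and hence $|y|\le\lambda'<1$. Proposition~\ref{prop:adiab} gives $|\Lambda(t)-\Lambda(0)|=o(1)$. Thus \eqref{boot} is strictly improved, and the result follows by continuity.
\end{proof}

\subsection{Filamentation outside the atmosphere}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}(ii)]
\emph{Step 1: the model flow.} Let $w(y):=K(y)-e_z=\nabla^\perp\ln\varphi(y)$. Its only zero, $(0,-1)$, lies on $\{\varphi=1\}$. The level set $\{\varphi=\lambda\}$ has the equation $y_z^2=\lambda^2e^{-2-2y_r}-y_r^2$. For $\lambda<1$ it consists of $\partial\cA_\lambda$ and one unbounded curve, and for $\lambda>1$ of one unbounded curve. The orbits of $w$ starting in $\mathcal C$ therefore go to infinity. Along them $y_z\to-\infty$, since $w\to-e_z$.

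In the half-plane $P:=\{y_z\le-2\}$ we have $w_z\le-1/2$. By compactness there are $\tau\ge2$, $\theta\in(0,1/2]$ and a neighborhood $\mathcal C'$ of $\mathcal C$ with two properties. The forward orbits starting in $\mathcal C'\cup P$ stay in $\{|y|\ge2\theta\}$, and those starting in $\mathcal C'$ satisfy $y_z\le-3$ at time $\tau$. Constants may now depend on $\tau$ and $\theta$.

\emph{Step 2: rescaling.} Fix $t_1\in[L^{-3/2},L^{-1}]$, and let $d:=\alpha Lt_1\le\alpha$, where $\alpha>0$ is small. Suppose, for a contradiction, that $\diam\supp\omega(t)\le d$ on $[0,t_1]$. Then $\supp\mu\subset B(b,d)$. As long as the bootstrap hypothesis holds, Proposition~\ref{prop:adiab} gives $|\Lambda(t)-\Lambda(0)|\le C\alpha\delta\le\delta/2$, and \eqref{U} gives $|R-X_r|\le C/L$. By continuity, it holds on all of $[0,t_1]$.

Set $\eta_0:=2X_r/L$, $y:=(x-b(t))/\eta_0$ and $s:=t/\eta_0^2$. Let $\bar\mu_s$ be the image of $\mu(t)$. It is transported by $V=\eta_0(u-\dot b)$. We apply Lemma~\ref{lem:vel} with $\eta=\theta\eta_0$, together with \eqref{Kexp} and \eqref{U}. With $S:=\{|y|\ge\theta/2\}$, and at the points of the support where $|y|\ge\theta$, we get
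\begin{equation}\label{model}
V(y)=w(y)+\int_SK(y-y')\dd\bar\mu_s(y')+O(\alpha)+o(1),\qquad\bar\mu_s(S)\le C\alpha .
\end{equation}

\emph{Step 3: the support follows the model flow.} Let $[s_0,s_0+\tau]\subset[0,t_1/\eta_0^2]$, and let $\bar y$ be an orbit of $w$ with $\bar y(s_0)\in(\mathcal C'\cup P)\cap\supp\bar\mu_{s_0}$. We claim that $\supp\bar\mu_{s_0+\tau}$ meets $B(\bar y(s_0+\tau),\theta)$.

Suppose not. In the reversed time $s':=s_0+\tau-s$, the velocity is $-V$. Consider
\[
\phi(s',y):=3-3\theta^{-2}e^{2s'/\theta^2}|y-\bar y(s)|^2 .
\]
At $s'=0$ this function is nonpositive on the support. The set $\{\phi>0\}$ lies in $B(\bar y(s),\theta)\subset\{|y|\ge\theta\}$. On that ball $|\nabla w|\le\theta^{-2}$, so $(\partial_{s'}-w\cdot\nabla)\phi\le0$, and the derivatives of $\phi$ are bounded in terms of $\theta$ and $\tau$. By \eqref{model}, Lemma~\ref{lem:barrier} applies with the minus sign if $\alpha$ and $\eps$ are small. It gives $\phi(\tau,\cdot)\le2$ on $\supp\bar\mu_{s_0}$. But $\phi(\tau,\bar y(s_0))=3$, and this contradiction proves the claim.

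\emph{Step 4: iteration.} By \eqref{b0}, $\supp\bar\mu_0$ meets $\mathcal C'$. By Steps 1 and 3, $\supp\bar\mu_\tau$ meets $P$. Each further application of Step 3 produces a point of the support whose axial coordinate is smaller by at least $\tau/2-\theta\ge\tau/4$. We can make $n=\lfloor t_1/(\eta_0^2\tau)\rfloor$ steps, and $n$ is large because $t_1\ge L^{-3/2}$. At some time $t\le t_1$, the support thus contains a point $x$ with
\[
b_z(t)-x_z\ge\eta_0\,\frac{(n-1)\tau}4\ge\frac{t_1}{8\eta_0}=\frac{Lt_1}{16X_r}.
\]
For small $\alpha$ this exceeds $d$, a contradiction. The statement follows with $c=\alpha$.
\end{proof}

\end{document}
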